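\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\title{Uniform heat kernel estimates and the distance on the Engel group and on filiform groups of any step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We determine the heat kernel up to a polynomial factor, uniformly in space and time, on every simply connected nilpotent Lie group that has an abelian normal subgroup of codimension one. The left-invariant sub-Riemannian or Riemannian structure is arbitrary. The class contains the Engel group and the model filiform groups of all steps. The correct exponent is in general not $d^2/4h$. It is a finite-dimensional minimax, constrained by the first eigenvalue of an anharmonic oscillator. The same minimax with the classical constraint is an exact formula for the Carnot--Carath\'eodory distance, which answers the question of Gaveau and Brockett for these groups. We also deduce the small-time profile of the heat kernel around the abnormal geodesics of the model filiform groups.

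\medskip
\noindent{\bf Mathematics Subject Classification (2020):} 58J37; 35H10; 35K08; 22E25; 53C17; 60J65

\medskip
\noindent{\bf Key words and phrases:} Abnormal geodesic; Carnot--Carath\'eodory distance; Engel group; Filiform group; Heat kernel; Occupation measure

\section{Introduction}

Let $\G$ be a simply connected nilpotent Lie group with identity $o$, and let $\Delta$ be a left-invariant sub-Laplacian on $\G$. Write $p_h$ for the convolution kernel of $e^{h\Delta}$ and $d(g)$ for the Carnot--Carath\'eodory distance from $o$ to $g$. On a Carnot group of homogeneous dimension $Q$, the classical bounds are
\[
C(\varpi)\,e^{-\frac{d(g)^2}{4(1-\varpi)h}}\le h^{Q/2}p_h(g)\le C\Big(1+\frac{d(g)}{\sqrt h}\Big)^{C}e^{-\frac{d(g)^2}{4h}},\qquad 0<\varpi<1;
\]
see \cite{VSC} and the references in \cite[\S1]{LMZ}. They imply Varadhan's formula, but the ratio of the two sides is exponentially large. A basic problem is to close this gap, that is, to find an exponent $S_h(g)$ for which
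\begin{equation}\label{AF}
p_h(g)=h^{-Q/2}\,\Theta(g,h)\,e^{-S_h(g)},\qquad \Theta^{\pm1}\le C\big(1+d(g)/\sqrt h\big)^C .
\end{equation}
A companion problem, which goes back to Gaveau \cite{G} and Brockett \cite{B}, is to compute $d$.

In step two there is a Fourier formula for $p_h$. In the cases that have been worked out, \eqref{AF} holds with $S_h=d^2/4h$ and $\Theta$ is known precisely. For Heisenberg and H-type groups see \cite{BGG,L07,E,L10}. Li, Mao and Zhang \cite{LMZ} solve both problems on the free step-two group with three generators, with uniform asymptotics for $\Theta$.

Much less is known in step three and higher. Representation theory expresses the heat kernel of the Engel group and of the filiform groups through anharmonic oscillators \cite{BGR,SM,AG}. These integrals oscillate, and it is observed in \cite[\S1]{LMZ} that even Varadhan's formula has not been recovered from them. The small-time bounds of Barilari, Boscain and Neel \cite{BBN} and of Neel and Sacchelli \cite{NS} hold in any step, but exclude endpoints of abnormal minimizers. Baudoin and Yang \cite{BY} recently proved Li--Yau and gradient inequalities on all Carnot groups by a method that avoids kernel asymptotics. To our knowledge, an exponent satisfying \eqref{AF} on the whole group has not been found for any Carnot group of step at least three.

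As for the distance, the cut time of the Engel group was determined by Ardentov and Sachkov \cite{AS}. The geodesics of the model filiform groups are described in \cite{AM,BM}, and \cite{BM} gives partial results on their minimality.

In this work we solve both problems for a family of groups of unbounded step which begins with the Heisenberg and Engel groups. Our estimate holds at all points, including those on or near abnormal geodesics. It is less precise than the one in \cite{LMZ} in one respect: we bound $\Theta$ as in \eqref{AF}, but we do not identify it up to constants.

\subsection{Notation}
The letters $C,c$ denote positive constants that depend only on the group and its metric, unless stated otherwise. We write $a_+=\max(a,0)$. The length of an interval $I$ is $|I|$, and $\R_k[s]$ is the space of real polynomials of degree at most $k$. For a finite measure $L$ on $\R$ we put $L(J)=\int J\,dL$ and $|L|=L(1)$. Euclidean Brownian motion has generator the Laplacian.

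\section{Description of the setting and statements of results}

\subsection{The groups}
Let $\mathfrak g$ be a non-abelian nilpotent Lie algebra with an abelian ideal $\fa$ of codimension one. Let $\mathcal D\subset\mathfrak g$ be any generating subspace with any scalar product; $\mathcal D=\mathfrak g$ is allowed. Choose an orthonormal basis $X,Y_1,\dots,Y_m$ of $\mathcal D$ with $Y_j\in\fa$, so that $\Delta=X^2+\sum_j Y_j^2$. We write
\[
g=(x,v)=\exp(v)\exp(xX),\qquad x\in\R,\ v\in\fa,
\]
and use the Haar measure $dx\,dv$. To $\lambda\in\fa^*$ we attach the $\R^m$-valued polynomial
\[
P_\lambda(s)=\big(\lambda(e^{s\ad X}Y_j)\big)_{1\le j\le m}.
\]
Since $\mathcal D$ generates $\mathfrak g$, the map $\lambda\mapsto P_\lambda$ is injective. Let $\cP$ be its image and $k$ the largest degree occurring in $\cP$. We regard $v$ as a linear form on $\cP$ by setting $v(P_\lambda)=\lambda(v)$.

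A horizontal curve from $o$ is the lift of a curve $(x(\cdot),y(\cdot))$ in $\R\times\R^m$ starting at $0$. Its length is the Euclidean length of that curve, and the $\fa$-component of its endpoint is given by
\begin{equation}\label{end}
v(P)=\int P(x)\cdot dy,\qquad P\in\cP .
\end{equation}

The main examples are the model filiform groups $\mathbb F_k$, also called jet spaces. For them
\[
m=1,\qquad \cP=\R_k[s],\qquad \Delta=\partial_x^2+\Big(\sum_{j=0}^k x^j\partial_{v_j}\Big)^2,\qquad v_j=v(s^j).
\]
They are Carnot groups of step $k+1$. The Heisenberg group is $\mathbb F_1$ and the Engel group is $\mathbb F_2$.

An \emph{interval for $x$} is an interval $I=[A,B]$, $A<B$, containing $0$ and $x$. We put $n_x(s)=1$ if $s$ lies between $0$ and $x$, and $n_x(s)=2$ otherwise. Thus a path from $0$ to $x$ with range $I$ crosses almost every $s\in I$ at least $n_x(s)$ times.

\subsection{Explicit expression for the distance}

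\begin{theo}\label{dist}
For every $g=(x,v)\in\G$,
\[
d(g)=\inf_I\ \max\Big\{v(F)+\int_I n_x\sqrt{1-|F|^2}\,ds\ ;\ F\in\cP,\ \max_I|F|\le1\Big\},
\]
where $I$ runs over the intervals for $x$.
\end{theo}

The inner problem is the maximization of a concave function on a compact convex set, and the outer problem has two variables. Set
\begin{equation}\label{Psi}
\Psi_I(P,E)=v(P)-hE+\int_I n_x\sqrt{(E-|P|^2)_+}\,ds,\qquad P\in\cP,\ E\in\R .
\end{equation}
Writing $P=aF$, $E=a^2$ and maximizing in $a\ge0$, we can restate Theorem \ref{dist} as
\begin{equation}\label{cl}
\frac{d(g)^2}{4h}=\inf_I\ \sup\big\{\Psi_I(P,E)\ ;\ E\ge\max_I|P|^2\big\}.
\end{equation}

\subsection{Uniform estimates for the heat kernel}
Let $\cE_I(P)$ be the largest Dirichlet eigenvalue of $\partial_s^2+|P|^2$ on $I$:
\[
\cE_I(P)=\sup\Big\{\int_I\big(|P|^2f^2-f'^2\big)\,ds\ ;\ f\in H^1_0(I),\ \int_If^2\,ds=1\Big\}.
\]
It increases with $I$. Replace the constraint in \eqref{cl} by its spectral counterpart:
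\begin{equation}\label{S}
S_h(g;I)=\sup\big\{\Psi_I(P,E)\ ;\ E\ge\cE_I(P)\big\},\qquad S_h(g)=\inf_I S_h(g;I).
\end{equation}
Since $\cE_I(P)\le\max_I|P|^2$, we have $S_h\ge d^2/4h$. Our main result is the following.

\begin{theo}\label{main}
For all $h>0$ and $g\in\G$,
\[
\big|\log p_h(g)+S_h(g)\big|\le C\log\big(2+d(g)+h+h^{-1}\big).
\]
\end{theo}

\begin{cor}\label{carnot}
Suppose that $\G$ is a Carnot group and $\mathcal D$ is its first layer. Then \eqref{AF} holds for all $h>0$ and $g\in\G$, with $S_h$ given by \eqref{S}.
\end{cor}

\subsection{Small-time asymptotics near abnormal geodesics}
The two exponents \eqref{cl} and \eqref{S} differ by much more than a logarithm. Consider $\mathbb F_k$ with $k\ge2$, its dilations $\delta_r$, and the abnormal geodesic $\ell\mapsto\exp(\ell Y_1)$. For $g_0=(x,w)$ define
\begin{equation}\label{kappa}
\kappa(g_0)=\frac12\inf_I\max_F\Big\{w(F)+\sqrt{|F''(0)|}+\int_In_x\sqrt{1-F^2}\,ds\Big\}.
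\end{equation}
Here $I$ runs over the intervals for $x$ having $0$ as an interior point, and $F\in\R_k[s]$ is subject to $F(0)=1=\max_I|F|$.

\begin{cor}\label{abn}
On $\mathbb F_k$, $k\ge2$, for fixed $\ell>0$ and $g_0$, we have as $h\to0^+$
\[
\log p_h\big(\exp(\ell Y_1)\,\delta_{\sqrt h}\,g_0\big)=-\frac{\ell^2}{4h}-\kappa(g_0)\frac{\ell}{\sqrt h}+o(h^{-1/2}).
\]
Moreover $\kappa(o)\ge\sqrt{8/3}$, with equality for $k=2$.
\end{cor}

Since $d(\exp(\ell Y_1))=\ell$, no estimate \eqref{AF} with $S_h=d^2/4h$ can hold on these groups. The term $\sqrt{|F''(0)|}$ is the ground state energy of a harmonic oscillator transverse to the abnormal line. A related oscillator appears in Montgomery's spectral study \cite{M}.

\subsection{Idea of the proof}
In \cite[\S2.5]{LMZ} the heat kernel is written as an integral over $\R^2$ of a positive kernel governed by a concave phase. We look for the same structure. Our two parameters are the minimum $A$ and the maximum $B$ of the Brownian coordinate $x$. Once they are fixed, the Laplace transform of the remaining variables is an explicit quotient of solutions of $u''=(E-|P|^2)u$, and its domain is $\{E>\cE_I(P)\}$. This step is a form of the classical decomposition of a diffusion at its extrema and of the Ray--Knight theorems; see \cite{PY,BS}. Chebyshev's exponential inequality then gives the upper bound.

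The main difficulty is to show that this inequality loses only a polynomial factor. Near an abnormal geodesic, $E$ is very close to $\cE_I(P)$ and the tilted law is far from Gaussian. We therefore move the saddle point by adding a large multiple of a volumetric barrier, a device taken from convex optimization \cite{V}. The gradient of this barrier is the square of a Cameron--Martin function $\psi$. Shifting the underlying Gaussian field by a multiple of $\psi$ makes the relevant quadratic map almost linear, and Brouwer's theorem finishes the argument.

Section \ref{s3} contains the integral expression and the preliminary estimates. Theorem \ref{dist} is proved in Section \ref{s4}, Theorem \ref{main} in Sections \ref{s5}--\ref{s7}, and the corollaries in Section \ref{s8}.

\section{A positive integral expression for the heat kernel}\label{s3}

\subsection{Sturm--Liouville operators}
Let $V$ be real and continuous on $I=[A,B]$, and let $H_V=-\partial_s^2+V$ with Dirichlet conditions. Define $W(a,b)=W_V(a,b)=u(b)$, where $u''=Vu$, $u(a)=0$ and $u'(a)=1$. We have $W(a,b)=-W(b,a)$, so $W$ solves the equation in each variable.

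Assume that $H_V>0$. Then $W(a,b)>0$ for $a<b$ in $I$, and $G=H_V^{-1}$ has the kernel
\begin{equation}\label{green}
G(a,b)=\frac{W(A,a)\,W(b,B)}{W(A,B)},\qquad a\le b .
\end{equation}
This is the reproducing kernel of $\cH=H^1_0(I)$ with the norm $\|f\|^2=\int_I(f'^2+Vf^2)$. For continuous $J$ and $f$, put $T_Jf=G(Jf)\in\cH$. On $\cH$ the operator $T_J$ is self-adjoint and of trace class, with $\langle T_Jf_1,f_2\rangle=\int Jf_1f_2$. Moreover
\begin{equation}\label{GY}
\|T_J\|_{\HS}\le\max_I|J|\ \tr G,\qquad W_{V+J}(A,B)=W_V(A,B)\det(1+T_J).
\end{equation}
The second formula is that of Gelfand and Yaglom \cite{GY}. If $\Xi$ is the centered Gaussian process with covariance $G$, then $\EE\, e^{-\frac12\int J\Xi^2}=\det(1+T_J)^{-1/2}$ whenever $H_{V+J}>0$.

\subsection{Decomposition according to the range}
Let $A<0\le x<B$. The case $x<0$ is obtained by reflection. Consider the random measure
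\[
L=L_1+L_2+\tfrac12(\Xi_1^2+\Xi_2^2)\,ds,
\]
built from four independent terms. The measures $L_1$ and $L_2$ are the occupation measures of Brownian motions started at $0$ and at $x$, stopped on leaving $I$. The processes $\Xi_1,\Xi_2$ are as above, for $V=0$.

Let $\Pi^+$ be $|I|^{-1}$ times the law of $L$, restricted to the event that the first motion exits at $A$ and the second at $B$. Define $\Pi^-$ with the exit points interchanged. If $H_V>0$, the Feynman--Kac formula and \eqref{GY} give the Laplace transforms $Z^\pm(V)=\int e^{-L(V)}\,\Pi^\pm(dL)$:
\begin{equation}\label{Z}
\begin{aligned}
Z^+(V)&=\frac{W(0,B)}{W(A,B)}\cdot\frac{W(A,x)}{W(A,B)}\cdot\frac1{W(A,B)},\\
Z^-(V)&=\frac{W(A,0)}{W(A,B)}\cdot\frac{W(x,B)}{W(A,B)}\cdot\frac1{W(A,B)} .
\end{aligned}
\end{equation}
Let $\cN_L$ be the centered Gaussian law on $\fa$ under which $v(P)$ has variance $2L(|P|^2)$.

\begin{prop}\label{rep}
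For every Borel function $\varphi\ge0$,
\[
\int_0^\infty\!\!\int_\G\varphi\,p_t\,dx\,dv\,dt=\int_\R dx\iint dA\,dB\int(\Pi^++\Pi^-)(dL)\int\cN_L(dv)\,\varphi(|L|,x,v),
\]
where $A<\min(0,x)$ and $B>\max(0,x)$.
\end{prop}

\begin{proof}
The function $p_t$ is the density of the lift $(x_t,v_t)$ of a Brownian motion $(x_t,y_t)$. Let $L$ be the occupation measure of $x$ up to time $t$, so that $|L|=t$. By \eqref{end}, the conditional law of $v_t$ given the path $x$ is $\cN_L$. It remains to identify the image of $dt\otimes\mathbb P$ under $(x_t,\min x,\max x,L)$.

For $V\ge0$, the Feynman--Kac formula reads
\[
\int_0^\infty\EE\big[e^{-L(V)};\ x_{[0,t]}\subset(A,B),\ x_t\in dx\big]\,dt=G(0,x)\,dx .
\]
Take $x\ge0$. The right side vanishes when $A=0$ or $B=x$. Since Wronskians are constant,
\[
\partial_B\frac{W(x,B)}{W(A,B)}=\frac{W(A,x)}{W(A,B)^2},\qquad -\partial_A\frac{W(A,a)}{W(A,B)}=\frac{W(a,B)}{W(A,B)^2}.
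\]
Hence $-\partial_A\partial_BG(0,x)=Z^+(V)+Z^-(V)$. Uniqueness of Laplace functionals completes the proof.
\end{proof}

We will tilt this expression. For $P\in\cP$, $E\in\R$ and $V=E-|P|^2$,
\begin{equation}\label{tilt}
e^{v(P)-E|L|}\,\Pi^\pm(dL)\,\cN_L(dv)=e^{-L(V)}\,\Pi^\pm(dL)\,\cN_L^P(dv).
\end{equation}
Here $\cN^P_L$ is the translate of $\cN_L$ whose mean is the linear form $P'\mapsto2L(P\cdot P')$ on $\cP$. Note that the bottom of the spectrum of $H_V$ is $E-\cE_I(P)$.

\subsection{Size of the Laplace transform}

\begin{lem}\label{wkb}
Let $M\ge2$ and $V\in\R_{2k}[s]$. Suppose that $|I|+\max_I|V|\le M$ and $H_V\ge1/M$. Then for $a<b$ in $I$,
\[
\Big|\log\frac{W(a,b)}{b-a}-\int_a^b\sqrt{V_+}\,ds\Big|\le C\log M .
\]
In particular, for $A<0\le x<B$,
\begin{equation}\label{Zb}
Z^\pm(V)\le\frac{M^C}{|I|}\,e^{-\int_In_x\sqrt{V_+}},\qquad Z^+(V)\ge M^{-C}\,\frac{B(x-A)}{|I|^3}\,e^{-\int_In_x\sqrt{V_+}} .
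\end{equation}
\end{lem}

\begin{proof}
Put $\omega(a,b)=W(a,b)/(b-a)$. The hypotheses imply that $\int(f'^2+Vf^2)$ and $\int f'^2$ are comparable on $H^1_0(I)$ within a factor $M^C$. The value of a Green kernel at $(b,b)$ is $\sup f(b)^2/\|f\|^2$. Thus, if $G$ and $G_0$ are the Green kernels of a subinterval $[a,c]$ for the potentials $V$ and $0$, then \eqref{green} gives
\[
\frac{\omega(a,b)\,\omega(b,c)}{\omega(a,c)}=\frac{G(b,b)}{G_0(b,b)}\in[M^{-C},M^C],\qquad a<b<c .
\]
After cutting $[a,b]$ into at most $4k+1$ pieces, we may therefore assume that $V$ is monotone and of one sign on it. Let $u=W(a,\cdot)$ and $\Sigma=\int_a^b\sqrt{V_+}$.

\emph{Case $V\ge0$.} Here $u'\ge1$, so $\omega\ge1$. The function $z=u'+\sqrt V\,u$ satisfies $z(a)=1$ and $z'=\sqrt V\,z+(\sqrt V)'u$. Reflecting $[a,b]$ does not change $W(a,b)$, so we may choose the direction of monotonicity. With $V$ decreasing we get $u'\le z\le e^\Sigma$, hence $\omega\le e^\Sigma$. With $V$ increasing we get
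\[
e^\Sigma\le z(b)=1+\int_a^bVu+\sqrt{V(b)}\,u(b)\le M^C\omega .
\]

\emph{Case $V\le0$.} Here $\Sigma=0$ and $u$ is concave, so $\omega\le1$. Let $f=u/u(b)$, and let $f_0$ be the affine function with the same boundary values. Then $f=f_0+G(|V|f_0)\le M^C$, where $G$ now refers to $[a,b]$. Therefore
\[
\frac1{u(b)}=f'(a)\le\frac1{b-a}+\int_a^b|V|f\le\frac{M^C}{b-a}.
\]
This proves the first assertion. Inserting it in \eqref{Z} gives \eqref{Zb}.
\end{proof}

\subsection{A priori bounds}
Until the end of Section \ref{s7} we fix $h$ and $g=(x,v)$, and put
\[
\Lambda=\Lambda_0+d(g)+h+h^{-1},
\]
where $\Lambda_0$ is a sufficiently large constant. We fix norms on $\cP$ and $\fa$. Then $|x|+|v|\le\Lambda^C$. For $0<\rho\le1/\Lambda$, the ball $B(g,\rho)$ contains the coordinate ball of radius $\rho^C$ about $g$ and lies in the one of radius $\Lambda^C\rho$.

We use two classical facts \cite[Chapter IV]{VSC}. The first is the parabolic Harnack inequality:
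\begin{equation}\label{Har}
p_t(g_1)\le C\,p_{t'}(g_2)\quad\text{if}\quad d(g_1,g_2)\le\rho\le1,\quad t\ge\rho^2,\quad\rho^2\le t'-t\le2\rho^2 .
\end{equation}
The second is the Gaussian lower bound $p_h(g)\ge c\,\mathrm{vol}(B(o,\sqrt h))^{-1}e^{-Cd(g)^2/h}$, which gives
\begin{equation}\label{GL}
p_h(g)\ge e^{-C\Lambda^3}.
\end{equation}

\begin{lem}\label{coer}
There is a constant $C_1$ with the following property. Let $0\in I$, $\Lambda^{-4}\le|I|\le\Lambda^4$, $h/2\le t\le h$ and $E\ge\cE_I(P)$. If
\[
v(P)-tE+\Lambda^5\big(1+\sqrt{E_+}\big)\ge0,
\]
then $\|P\|+|E|+\max_I|P|^2\le\Lambda^{C_1}$. In particular, if $I$ is an interval for $x$, the supremum defining $S_h(g;I)$ is attained at a point satisfying this bound.
\end{lem}

\begin{proof}
Test $\cE_I(P)$ with the first Dirichlet eigenfunction of $I$. By equivalence of norms on polynomials, $E\ge c\max_I|P|^2-\pi^2|I|^{-2}$. Hence $E\ge-\Lambda^C$ and $\|P\|\le\Lambda^C\max_I|P|\le\Lambda^C(1+\sqrt{E_+})$. The hypothesis now gives $tE\le\Lambda^C(1+\sqrt{E_+})$, and the bound follows. For the last assertion, note that $(0,0)$ is admissible with $\Psi_I(0,0)=0$, and that $\Psi_I(P,E)\ge0$ implies the hypothesis with $t=h$.
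\end{proof}

\section{The Gaveau--Brockett problem: proof of Theorem \ref{dist}}\label{s4}

Denote by $D_I$ the maximum in the statement. Take a horizontal curve from $o$ to $g$, and an interval $I$ for $x$ containing the range $I_0$ of its $x$-coordinate. If $\max_I|F|\le1$, then along the curve
\[
F(x)\cdot\dot y+\sqrt{1-|F(x)|^2}\,|\dot x|\le\sqrt{\dot x^2+|\dot y|^2}.
\]
Integrating and using \eqref{end}, we see that $D_I$ is at most the length of the curve plus $2|I\setminus I_0|$. Hence $\inf_ID_I\le d(g)$.

Conversely, fix $I$ and assume $x\ge0$. For $q\in L^1(I;\R^m)$, let the first coordinate $s$ run through $0\to A\to B\to x$, and let $dy=q(s)\,|ds|/n_x(s)$. This curve has length $\int_I\sqrt{n_x^2+|q|^2}$ and ends at $(x,v_q)$, where $v_q(P)=\int_IP\cdot q$. The map $q\mapsto v_q$ is onto $\fa$. Consequently
\[
\beta(v)=\inf\Big\{\int_I\sqrt{n_x^2+|q|^2}\,ds\ ;\ v_q=v\Big\}
\]
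is a finite convex function on $\fa$, and $d(x,v)\le\beta(v)$. Its Legendre transform is
\[
\beta^*(F)=\sup_q\int_I\Big(F\cdot q-\sqrt{n_x^2+|q|^2}\Big)ds .
\]
This equals $-\int_In_x\sqrt{1-|F|^2}$ if $\max_I|F|\le1$, and $+\infty$ otherwise. Therefore $\beta(v)=\beta^{**}(v)=D_I$, and $d(g)\le D_I$. \qed

\section{The upper bound in Theorem \ref{main}}\label{s5}

Let $\rho=\Lambda^{-N}$, where the constant $N$ is chosen below, and let
\[
\Omega=[h+\rho^2,h+2\rho^2]\times B(g,\rho).
\]
By \eqref{Har}, $p_h(g)\le\Lambda^C\int_\Omega p_t$. We compute this integral with Proposition \ref{rep}, and write $(t,x',v')$ for the points of $\Omega$.

For $1/\Lambda\le t\le2\Lambda$, the probability that the range of a Brownian motion on $[0,t]$ has length outside $[\Lambda^{-3},\Lambda^3]$ is at most $Ce^{-c\Lambda^5}$. By \eqref{GL}, these paths contribute at most $p_h(g)/2$ to our bound. The remaining parameters $(x',A,B)$ fill a set of volume at most $\Lambda^C$.

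Fix such parameters, and put $I=[A,B]$ and $I'=[A-\rho,B+\rho]$. Since $|x'-x|\le\rho$, the interval $I'$ is an interval for $x$. Let $(P,E)$ be the maximizer for $S_h(g;I')$ given by Lemma \ref{coer}, and set
\[
E'=E+1/\Lambda,\qquad V=E'-|P|^2 .
\]
As $E\ge\cE_{I'}(P)\ge\cE_I(P)$, we have $H_V\ge1/\Lambda$ on $I$. If $N$ is large in terms of $C_1$, then $v'(P)-tE'\ge v(P)-hE-2$ on $\Omega$, and
\[
\int_In_{x'}\sqrt{V_+}\ge\int_{I'}n_x\sqrt{(E-|P|^2)_+}-1 .
\]
By \eqref{tilt} and \eqref{Zb}, the contribution of $(x',A,B)$ is at most
\[
Ce^{-v(P)+hE}\big(Z^+(V)+Z^-(V)\big)\le\Lambda^Ce^{-S_h(g;I')}\le\Lambda^Ce^{-S_h(g)}.
\]
Integration over the parameters gives
\begin{equation}\label{up}
p_h(g)\le\Lambda^Ce^{-S_h(g)} .
\end{equation}

\section{A small ball estimate for the occupation measure}\label{s6}

In this section we fix $A<0\le x<B$ and a continuous $V$ with $H_V>0$. Let $\cJ=\R_{2k}[s]$ and $r=2k+1$. All constants in this section depend only on $k$. In particular they do not depend on the spectral gap of $H_V$.

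Consider the probability measure
\[
\Pi^V(dL)=Z^+(V)^{-1}e^{-L(V)}\,\Pi^+(dL),
\]
and let $\bar L$ be its mean. Under $\Pi^V$ the four terms of $L$ remain independent, and $\Xi_1,\Xi_2$ have covariance $G=H_V^{-1}$. We write
\[
L=L'+\tfrac12\Xi^2\,ds,\qquad\Xi=\Xi_1 .
\]
By \eqref{GY}, the second derivative of $-\log W_{V+\tau J}(A,B)$ at $\tau=0$ is $\|T_J\|^2_{\HS}$. The same formula on subintervals shows that $\log W_{V+\tau J}(0,B)$ and $\log W_{V+\tau J}(A,x)$ are concave in $\tau$. In view of the factors in \eqref{Z}, it follows that
\begin{equation}\label{var}
\operatorname{Var}L'(J)\le\tfrac52\|T_J\|_{\HS}^2 .
\end{equation}

\subsection{The barrier and its gradient}
With $b_i(s)=((s-A)/|I|)^i$, define
\[
\cB(V)=\tfrac12\log\det\big(\tr T_{b_i}T_{b_j}\big)_{0\le i,j\le2k}.
\]

\begin{lem}\label{bar}
There is $\psi\in\cH$ with $\|\psi\|^2\le r$ such that, for all $J\in\cJ$,
\[
\frac d{d\tau}\Big|_{\tau=0}\cB(V+\tau J)=-\int_IJ\psi^2\,ds,\qquad\|T_J\|^3\le C\,\|T_J\psi\|\,\|T_J\|_{\HS}^2 .
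\]
\end{lem}

\begin{proof}
Let $J_1,\dots,J_r$ be an orthonormal basis of $\cJ$ for the scalar product $\tr T_JT_{J'}$. The operator $U=\sum_iT_{J_i}^2$ is nonnegative, has trace $r$, and does not depend on the basis. Write $U=\sum_l\phi_l\otimes\phi_l$ with $\phi_l\in\cH$ and $\sum_l\|\phi_l\|^2=r$, and set
\[
\psi=\Big(\sum_l\phi_l^2\Big)^{1/2}.
\]
The derivative of $G$ in the direction $J$ is $-GJG$. Hence the derivative of $\cB$ is $-\tr(T_JU)=-\int J\psi^2$.

The function $u=W(A,\cdot)+W(\cdot,B)$ is positive on $I$ and solves $u''=Vu$. Therefore
\begin{equation}\label{gs}
\|f\|^2=\int_Iu^2\big((f/u)'\big)^2\,ds,\qquad f\in\cH .
\end{equation}
Since $((\psi/u)')^2\le\sum_l((\phi_l/u)')^2$, we obtain $\|\psi\|^2\le r$. This is the convexity inequality of \cite{HO}.

For the last assertion, assume $\|T_J\|_{\HS}=1$. Let $e$ be a unit eigenvector of $T_J$ whose eigenvalue $\tau$ satisfies $|\tau|=\|T_J\|\le1$. Then $U\ge T_J^2\ge\tau^2\,e\otimes e$. Evaluating these quadratic forms at $G(\cdot,s)$ gives $\psi(s)\ge|\tau e(s)|$ for every $s$.

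On the convex cone $\{|\tau a|\le b\}$, the function $a^2/b$ is homogeneous of degree one, and its partial derivatives are bounded by $2/|\tau|$ and $1/\tau^2$. By \eqref{gs}, the function $f=e^2/\psi$, defined as $0$ where $\psi=0$, belongs to $\cH$ and satisfies $\|f\|\le(2+\sqrt r)/\tau^2$. Finally,
\[
\langle T_J\psi,f\rangle=\int_IJe^2\,ds=\tau ,
\]
so $|\tau|^3\le(2+\sqrt r)\,\|T_J\psi\|$.
\end{proof}

\subsection{The estimate}

\begin{prop}\label{ball}
There are $K\ge1$ and $c>0$, depending only on $k$, such that the measure $L^*=\bar L+K\psi^2\,ds$ satisfies
\[
\Pi^V\Big(|L(J)-L^*(J)|\le\varepsilon\|T_J\|_{\HS}\ \text{ for all }J\in\cJ\Big)\ge c\,\varepsilon^{2r},\qquad0<\varepsilon\le1 .
\]
\end{prop}

\begin{proof}
Put $\zeta=\sqrt{2K}\,\psi+\Xi$. Equip $\cJ$ with the Euclidean norm
\[
|J|_*^2=\EE\|T_J\zeta\|^2=2K\|T_J\psi\|^2+\|T_J\|_{\HS}^2,
\]
and use it to identify $\cJ$ with its dual. Lemma \ref{bar} gives
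\begin{equation}\label{op}
\|T_J\|\le\eta\,|J|_*,\qquad\eta=CK^{-1/6}.
\end{equation}
For $a\in\cJ$ let $\zeta^a=\zeta+T_a\zeta$, and consider the random linear form
\[
F^a(J)=L'(J)+\tfrac12\int_IJ(\zeta^a)^2\,ds-L^*(J).
\]
Expanding the square, we find $F^a=F^0+\Gamma a+q(a)$, where
\[
(\Gamma a)(J)=\langle T_J\zeta,T_a\zeta\rangle,\qquad q(a)(J)=\tfrac12\langle T_JT_a\zeta,T_a\zeta\rangle .
\]

\emph{Step 1. A good event.} The form $F^0$ is centered. By \eqref{var},
\[
\operatorname{Var}F^0(J)\le2K\|T_J\psi\|^2+3\|T_J\|^2_{\HS}\le3|J|_*^2 .
\]
Thus $|F^0|_*\le R_0:=4\sqrt r$ with probability at least $3/4$.

The mean of $\Gamma$ is the identity. In an eigenbasis of $T_J$ we have $\|T_J\zeta\|^2=\sum_j\tau_j^2(\beta_j+\xi_j)^2$, where the $\beta_j$ are the coordinates of $\sqrt{2K}\psi$ and the $\xi_j$ are independent standard normal variables. The variance of this sum is
\[
\sum_j\tau_j^4(4\beta_j^2+2)\le4\eta^2|J|_*^4 .
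\]
By polarization, $\EE\|\Gamma-\mathrm{Id}\|^2\le C\eta^2$. We now fix $K$ so large that $\eta R_0\le1/30$ and that $\|\Gamma-\mathrm{Id}\|\le1/4$ with probability at least $3/4$. With probability at least $1/2$, both this bound and $|F^0|_*\le R_0$ hold.

\emph{Step 2. Solving $F^a=0$.} On this event, \eqref{op} gives $|q(a)|_*\le\eta|a|_*^2$. Hence the map $a\mapsto-\Gamma^{-1}(F^0+q(a))$ sends the ball $\{|a|_*\le2R_0\}$ into itself. By Brouwer's theorem, $F^a=0$ at some point of this ball. Also, $a\mapsto F^a$ is $2$-Lipschitz on $\{|a|_*\le3R_0\}$. So, for $0<\varepsilon'\le1$, the set of $a$ in the larger ball with $|F^a|_*\le\varepsilon'$ contains a ball of radius $\varepsilon'/2$. By Fubini's theorem there is a deterministic $a$ with $|a|_*\le3R_0$ and
\begin{equation}\label{fub}
\mathbb P\big(|F^a|_*\le\varepsilon'\big)\ge c\,\varepsilon'^{\,r}.
\end{equation}

\emph{Step 3. Removing the shift.} For this $a$ we have $\|T_a\|\le1/10$ and $\|T_a\|_{\HS}\le3R_0$. The process $\zeta^a$ is Gaussian and independent of $L'$. Its mean $\mu=\sqrt{2K}(1+T_a)\psi$ has bounded norm in $\cH$. Its covariance operator on $\cH$ is $(1+T_a)^2$, with eigenvalues $\sigma_j\in[0.81,1.21]$ satisfying $\sum_j(\sigma_j-1)^2\le C$. Therefore the law of $\zeta^a$ has a density with respect to the law of $\Xi$, and the second moment of this density is
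\[
\prod_j\big(1-(\sigma_j-1)^2\big)^{-1/2}\exp\Big(\sum_j\frac{\mu_j^2}{2-\sigma_j}\Big)\le C .
\]
By \eqref{fub} and the Cauchy--Schwarz inequality, $\Pi^V(|L-L^*|_*\le\varepsilon')\ge c\,\varepsilon'^{\,2r}$. Since $|J|_*^2\le(2Kr+1)\|T_J\|_{\HS}^2$, it suffices to take $\varepsilon'=\varepsilon/\sqrt{2Kr+1}$.
\end{proof}

\section{The lower bound in Theorem \ref{main}}\label{s7}

Replacing $X$ by $-X$ if necessary, we assume $x\ge0$. By \eqref{GL} and \eqref{up}, $S_h(g)\le C\Lambda^3$. Choose $I_0=[A_0,B_0]$ with $S_h(g;I_0)\le S_h(g)+1$. Taking $P=0$ in \eqref{S} shows that
\[
S_h(g;I_0)\ge\max\big(|I_0|^2/4h,\ \pi^2h/|I_0|^2\big).
\]
Hence $\Lambda^{-3}\le|I_0|\le\Lambda^3$.

Let $\rho=\Lambda^{-N}$, with $N$ large in terms of $C_1$. Choose $\rho_1=\rho^C\le\rho^2$ such that $(x',v')\in B(g,\rho)$ whenever $|x'-x|\le\rho_1$ and $|v'-v|\le\rho_1$. Put $t=h-\frac32\rho^2$, and fix parameters
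\begin{equation}\label{box}
x'\in[x,x+\rho_1],\qquad A\in[A_0-2\rho,A_0-\rho],\qquad B\in[B_0+2\rho,B_0+3\rho].
\end{equation}
Below, $I=[A,B]$, and $\Pi^+$, $Z^+$, $\cB$ refer to $(x',A,B)$.

\medskip
\emph{Step 1. The modified saddle point.} With $V=E-|P|^2$ and the constant $K$ of Proposition \ref{ball}, define on the open set $\{E>\cE_I(P)\}$
\[
\Phi(P,E)=v(P)-tE-\log\frac{Z^+(V)}{Z^+(0)}-K\big(\cB(V)-\cB(0)\big).
\]
Note that $\Phi(0,0)=0$. We claim that $\Phi$ attains its maximum.

The three factors in \eqref{Z} are Laplace transforms, so they decrease when $V$ increases. We have $V\le E_+$, and for the constant potential $E_+$ the ratio $W(a,b)/(b-a)$ lies between $1$ and $e^{(b-a)\sqrt{E_+}}$. Hence
\[
Z^+(V)\ge Z^+(0)\,e^{-3|I|\sqrt{E_+}} .
\]
Next, let $J\in\cJ$. By Markov's inequality for polynomials, $|J|\ge\frac12\max_I|J|$ on a subinterval of length $c|I|$. Testing $T_J$ with the first Dirichlet eigenfunction of that subinterval gives
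\[
\|T_J\|_{\HS}\ge\frac{c\max_I|J|}{|I|^{-2}+E_+}.
\]
Thus $\cB(V)\ge-C\log(\Lambda+E_+)$, while $\cB(0)\le C\log\Lambda$ by \eqref{GY}. Altogether,
\[
\Phi(P,E)\le v(P)-tE+\Lambda^5\big(1+\sqrt{E_+}\big).
\]
By Lemma \ref{coer}, the set $\{\Phi\ge0\}$ is bounded. As $E-\cE_I(P)\to0$ in a bounded set, $W(A,B)\to0$ and the first two factors of $Z^+$ stay bounded below, so $\Phi\to-\infty$. This proves the claim. We fix a maximizer $(P,E)$. It satisfies the bound of Lemma \ref{coer}, in which $C_1$ does not depend on $N$.

\medskip
\emph{Step 2. The critical point equations.} The derivative of $-\log Z^+$ in a direction $J$ is $\bar L(J)$. By Lemma \ref{bar}, the equation $d\Phi=0$ therefore reads
\begin{equation}\label{crit}
|L^*|=t,\qquad2L^*(P\cdot P')=v(P')\quad\text{for all }P'\in\cP .
\end{equation}
The term $\frac12(\Xi_1^2+\Xi_2^2)\,ds$ has mean mass $\tr G$. Hence $\tr G\le|\bar L|\le t\le\Lambda$. It follows that $H_V\ge1/\Lambda$ and, by \eqref{GY}, that $\|T_J\|_{\HS}\le\Lambda\max_I|J|$.

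\medskip
\emph{Step 3. The tilted probability.} Apply Proposition \ref{ball} with $\varepsilon=\Lambda^{-N'}$, where $N'$ is large in terms of $N$. By \eqref{crit}, on an event of $\Pi^V$-probability at least $\Lambda^{-C}$ we have $\big||L|-t\big|\le\rho^2/2$, and the mean of $\cN_L^P$ is within $\rho_1/2$ of $v$. On this event the covariance of $\cN^P_L$ is at most $\Lambda^C$. So $\cN_L^P$ gives mass at least $\Lambda^{-C}$ to the ball of radius $\rho_1/2$ about its mean. Consequently the set
\[
\mathcal A=\big\{(L,v')\ ;\ h-2\rho^2\le|L|\le h-\rho^2,\ |v'-v|\le\rho_1\big\}
\]
has probability at least $\Lambda^{-C}$ under $\Pi^V(dL)\,\cN_L^P(dv')$.

\medskip
\emph{Step 4. Conclusion.} On $\mathcal A$ we have $v'(P)-E|L|\le v(P)-hE+1$. Also $B\ge\rho$ and $x'-A\ge\rho$ by \eqref{box}. Hence \eqref{tilt} and \eqref{Zb} yield
\begin{align*}
\int_{\mathcal A}\Pi^+(dL)\,\cN_L(dv')&\ge\Lambda^{-C}e^{-v(P)+hE}Z^+(V)\\
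&\ge\Lambda^{-C}\exp\Big(-v(P)+hE-\int_In_{x'}\sqrt{V_+}\Big)\ge\Lambda^{-C}e^{-\Psi_{I_0}(P,E)} .
\end{align*}
The last inequality uses $|I\setminus I_0|+|x'-x|\le6\rho$ and $|E|\le\Lambda^{C_1}$. Since $E\ge\cE_I(P)\ge\cE_{I_0}(P)$, we have
\[
\Psi_{I_0}(P,E)\le S_h(g;I_0)\le S_h(g)+1 .
\]
Integrate over \eqref{box}, and use Proposition \ref{rep} and \eqref{Har}:
\[
p_h(g)\ge c\int_{h-2\rho^2}^{h-\rho^2}\int_{B(g,\rho)}p_{t'}\,dx'\,dv'\,dt'\ge\Lambda^{-C}e^{-S_h(g)} .
\]
Together with \eqref{up}, this proves Theorem \ref{main}. \qed

\section{Consequences of the main theorem}\label{s8}

\subsection{Proof of Corollary \ref{carnot}}
On a Carnot group, $\cP$ is invariant under $P\mapsto\tilde P=aP(a\,\cdot)$ for $a>0$, and $(\delta_av)(P)=v(\tilde P)$. Moreover $\cE_{I/a}(\tilde P)=a^2\cE_I(P)$. The substitution $(I,P,E)\mapsto(I/a,\tilde P,a^2E)$ in \eqref{S} shows that $S_h(g)=S_1(\delta_{h^{-1/2}}g)$. Since $p_h(g)=h^{-Q/2}p_1(\delta_{h^{-1/2}}g)$, it suffices to apply Theorem \ref{main} at time $1$. \qed

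\subsection{Proof of Corollary \ref{abn}}
Let $R=\ell/\sqrt h$ and $g_R=\exp(RY_1)\,g_0$. By scaling and Theorem \ref{main}, we must prove that
\[
S_1(g_R)=R^2/4+\kappa(g_0)R+o(R)\qquad\text{as }R\to+\infty .
\]
For the point $g_R$ and time $1$,
\[
\Psi_I(P,E)=RP(0)+w(P)-E+\int_In_x\sqrt{(E-P^2)_+}\,ds .
\]
Denote the expression in braces in \eqref{kappa} by $\chi_I(F)$. In this proof, constants may depend on $g_0$ and on any interval that has been fixed.

\medskip
\emph{Upper bound.} Fix $I$ with $0$ in its interior, and let $(P,E)$ maximize $\Psi_I$. The choice $(R/2,R^2/4)$ shows that the maximum is at least $R^2/4-CR$. As in Lemma \ref{coer}, $\max_IP^2\le C(1+E_+)$. It follows that $E=a^2$ with $a$ comparable to $R$, and that $F=P/a$ stays bounded.

Along a subsequence, $F\to F_\infty$. We have $\max_I|F_\infty|\le1$, since otherwise $\cE_I(P)>E$ for large $R$. The lower bound on $\Psi_I$ then forces $F_\infty(0)=1$ and $a/R\to1/2$. In particular $F_\infty'(0)=0$ and $F''_\infty(0)\le0$.

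For $\nu>0$, test $\cE_I(P)$ with $e^{-a\nu s^2/2}$ multiplied by an even cutoff. The odd terms of $F^2$ integrate to zero, and we get
\[
a^2\ge\cE_I(P)\ge a^2F(0)^2-a\Big(\frac\nu2+\frac{|F_\infty''(0)|}{2\nu}\Big)-o(a).
\]
Optimizing in $\nu$ gives $aF(0)\le a+\frac12\sqrt{|F_\infty''(0)|}+o(1)$. Since $aR-a^2\le R^2/4$, we obtain
\[
S_1(g_R;I)\le R^2/4+\tfrac12R\,\chi_I(F_\infty)+o(R).
\]
Taking the infimum over $I$ proves the upper bound.

\medskip
\emph{Lower bound.} Choose $I_R$ with $S_1(g_R;I_R)\le S_1(g_R)+1$, and put $M=\max_{I_R}|s|$. If $M\ge1$, the choice $P=\frac R2(1-s^2/M^2)$, $E=R^2/4$ gives
\[
S_1(g_R;I_R)\ge R^2/4+cRM-CR .
\]
By the upper bound, $M$ stays bounded. Along a subsequence, $I_R$ tends to a possibly degenerate interval $I_\infty$.

Given $\varepsilon>0$, let $I$ contain $I_\infty$ in its interior, with $|I\setminus I_\infty|\le\varepsilon$. Choose $F$ as in \eqref{kappa} with $\chi_I(F)\ge2\kappa(g_0)-\varepsilon$. By taking a convex combination with $1-s^2/\max_Is^2$, we may assume that $F''(0)<0$ and that $|F|<1$ on $I\setminus\{0\}$. The harmonic approximation for a single nondegenerate well \cite{Si} gives
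\[
\cE_I(aF)=a^2-a\sqrt{|F''(0)|}+o(a),\qquad a\to+\infty .
\]
Take $a=R/2$, $P=aF$ and $E=\cE_I(P)$. This pair is admissible for $I_R$ when $R$ is large, and
\[
S_1(g_R;I_R)\ge R^2/4+\tfrac12R\,\big(\chi_I(F)-2\varepsilon\big)+o(R).
\]
Since $\varepsilon$ is arbitrary, the lower bound follows.

\medskip
\emph{The value at $g_0=o$.} Let $M=\max_I|s|$. The polynomial $F=1-2s^2/M^2$ is admissible for every $k\ge2$, and
\[
\tfrac12\chi_I(F)\ge\frac1M+\frac{2M}3\ge\sqrt{8/3}.
\]
For $k=2$, take $M^2=3/2$ and $I=[-\varepsilon,M]$. The admissible polynomials are $1-\mu s^2$ with $0\le\mu\le2/M^2$, and
\[
\tfrac12\chi_I(1-\mu s^2)\le\varepsilon+\sqrt{\mu/2}+\int_0^M\sqrt{1-(1-\mu s^2)^2}\,ds .
\]
The right side is concave in $\mu$, and its derivative at $\mu=2/M^2$ is $M/4-M^3/6=0$. Its maximum is therefore $\varepsilon+\sqrt{8/3}$. \qed

\begin{remark}
On $\mathbb F_k$, an abnormal curve has constant $x$-coordinate. So if $g\notin\exp(\R Y_1)$, every minimizer from $o$ to $g$ is normal, hence analytic, and has no abnormal subarc. Then \cite{BBN} gives $\log p_h(g)=-d(g)^2/4h+O_g(\log\frac1h)$ as $h\to0^+$. For $k\ge2$, Corollary \ref{abn} shows that this fails at every $g\ne o$ on the abnormal line. Corollary \ref{carnot} covers both behaviours, and the transition between them, with a single constant.
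\end{remark}

\end{document}
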